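\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{What are the Betti numbers of a random real hypersurface\\ when the curvature is not positive?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the asymptotics of the expected Betti numbers of a random real hypersurface of degree $d$ in a real projective $n$-manifold, for an arbitrary $C^2$ Hermitian metric on an ample line bundle. Divided by $d^{n/2}$, each of them converges to a universal constant times the volume of the real part of the bulk of the equilibrium metric. No assumption is made on the curvature. We also find the optimal growth for $C^{1,\alpha}$ metrics, and show that the bound $O(d^{n/2})$ fails for big line bundles. The proofs rest on a dichotomy for plurisubharmonic functions with bounded Hessian.
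\end{abstract}

\section*{Introduction}

By the inequalities of Harnack--Klein and Smith--Thom, the total Betti number of a smooth real hypersurface of degree $d$ in an $n$-dimensional real projective manifold is at most of order $d^n$. A random hypersurface has far less topology. Let $(X,c_X)$ be a connected smooth real projective manifold of positive dimension $n$, with non-empty real locus $\R X$, and let $L$ be a real ample line bundle over $X$. A real Hermitian metric $h$ on $L$ and a continuous positive $c_X$-invariant density $dx$ on $X$ define an $L^2$-scalar product, hence a Gaussian measure, on the space $\R H^0(X;L^d)$ of real sections. We write $E(b_i)$ and $E(b_*)$ for the expected $i$-th and total Betti numbers, with $\Z/2\Z$ coefficients, of the real vanishing locus $\R C_\sigma$ of a random section $\sigma$.

When $h$ is smooth with positive curvature and $n>1$, Gayet and Welschinger \cite{GW1} proved that $E(b_*)=o(d^n)$, and that $E(b_*)=O(d^{n/2}(\log d)^n)$ for surfaces and products of curves. They later bounded each $E(b_i)$ from above \cite{GW2} and from below \cite{GW3} by multiples of $\Vol_h(\R X)d^{n/2}$, and asked in \cite{GW3} whether the quotient has a universal limit. The theory of Nazarov and Sodin \cite{NS2} gives such a limit for the number of components. For higher Betti numbers, Wigman \cite{Wi} obtained a local limit in which the large components are discarded, and left the global one open. All these results use the positivity of the curvature, which gives the random section a non-degenerate scaling limit at every point. Without positivity, the closest result that we know is due to Bayraktar \cite{Ba}. It counts the real roots of polynomials in one variable, for radial weights.

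What happens for an arbitrary metric? Write $h=e^{-\phi}$ in local frames, and let $\omega=dd^c\phi=\frac{i}{2\pi}\partial\bar\partial\phi$. Following Berman \cite{Be}, the \emph{equilibrium weight} $\phi_e$ is the largest plurisubharmonic (psh) weight on $L$ such that $\phi_e\le\phi$. The \emph{contact set} is $D_h=\{\phi_e=\phi\}$. When $h$ is $C^2$, the \emph{bulk} $B_h$ is the set of interior points of $D_h\subset X$ at which $\omega$ is positive. The metric $\omega(\cdot,i\cdot)$ induces a Riemannian volume $\Vol_h$ on $\R X\cap B_h$.

\begin{theorem}\label{main}
There are positive constants $a_{n,i}$, $0\le i\le n-1$, depending only on $n$ and $i$, with the following property. For every real ample line bundle $L$ over $X$ and every real Hermitian metric $h$ of class $C^2$ on $L$, whatever its curvature,
$$\lim_{d\to\infty}d^{-n/2}E(b_i)=a_{n,i}\Vol_h(\R X\cap B_h).$$
\end{theorem}

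If $\omega\ge0$, then $D_h=X$ and the limit is $a_{n,i}\Vol_h(\R X)$. This contains the answer to the question of \cite{GW3} on Betti numbers. The next two results show what the remaining hypotheses, regularity and ampleness, are needed for.

\begin{theorem}\label{holder}
Let $L$ be ample and let $h$ be a real Hermitian metric on $L$ of arbitrary curvature. If $h$ is $C^1$, then $E(b_*)=o(d^n)$. If $h$ is $C^{1,\alpha}$ with $0<\alpha\le1$, then
$$E(b_*)=O(d^{n/(1+\alpha)}).$$
For every $(X,L)$ and every $\alpha$, this order is attained by some $C^{1,\alpha}$ metric.
\end{theorem}

\begin{theorem}\label{big}
There is a smooth real projective manifold of dimension $n=32$, carrying a big real line bundle with a smooth real metric, for which $E(b_0)\ge c\,d^{\frac n2+\frac18}$ for some $c>0$ and all large $d$.
\end{theorem}

The difficulty lies outside the bulk. There the Bergman kernel is in general only known up to a power of $d$, see \cite{Be}. Moreover, results which hold almost everywhere on $X$ say nothing on $\R X$, which may lie inside the boundary of $D_h$. We attach to each real point a radius $\rho$, roughly that of the largest straight disc along which $d\phi_e$ is almost harmonic, in units of $1/\sqrt d$. A theorem of Berndtsson implies that the one-jet of the random section degenerates at most like a power of $\rho$. On the other hand, the points of radius about $\rho$ can be covered by long tubes, each containing few critical points of a Morse function on $\R C_\sigma$. These points therefore contribute $O(\rho^{-\epsilon}d^{n/2})$ to the Betti numbers. Finally, $\rho$ tends to infinity at almost every real point outside the bulk.

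The first section studies psh functions with bounded Hessian on $\C^n$. The second one applies this study to the equilibrium weight and to the jets of random sections. In the third one we estimate the number of critical points and prove the three theorems.

\tableofcontents

\section{Plurisubharmonic functions with bounded Hessian}

Fix $\kappa>0$ and let $\PP$ be the set of psh functions $J$ on $\C^n$ with $\kappa$-Lipschitz gradient. We call $J$ \emph{real} if $J(\bar z)=J(z)$. In this section, constants depend only on $n$ and $\kappa$.

\subsection{Flat directions and flat tubes}

For $J\in\PP$ and $z,\xi\in\C^n$, set
$$M(z,\xi)=\frac1{2\pi}\int_0^{2\pi}J(z+e^{i\theta}\xi)\,d\theta-J(z),\qquad m=\sqrt M.$$
Then $0\le M\le C|\xi|^2$, the function $M$ is psh in $\xi$, and $M(z,\zeta\xi)\le M(z,\xi)$ for $|\zeta|\le1$. Since $M$ is non-negative with Lipschitz gradient on $\C^{2n}$, we have $|\nabla M|^2\le CM$. Hence \emph{$m$ is $C$-Lipschitz in $(z,\xi)$}.

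We fix the constants
$$t=4(n+2)(n+3)+2,\qquad \Gamma=2t(2n+1),\qquad \epsilon=(20n)^{-n-1}.$$

\begin{definition}
The flatness radius $\rho_J(z)\in[2,\infty]$ is the least $\rho\ge2$ such that $M(z,\xi)\ge\Gamma\log|\xi|$ for all $|\xi|\ge\rho$. A complex subspace $V$ is $(\ell,a)$-flat at $z$ if $m(z,\xi)\le a$ for all $\xi\in V$ with $|\xi|\le\ell$.
\end{definition}

The function $\rho_J$ is lower semicontinuous, hence measurable.

\begin{lemma}\label{span}
Let $\ell\ge1$ and let $v$ be a unit vector at distance at least $\ell^{-1/4}$ from $V$. If $V$ and $\C v$ are $(\ell,a)$-flat at $z$, then $V\oplus\C v$ is $(\frac12\ell^{1/4},a+C)$-flat at $z$.
\end{lemma}

\begin{proof}
A vector of $V\oplus\C v$ of norm at most $\frac12\ell^{1/4}$ is of the form $\xi+\zeta v$, with $\xi\in V$ and $|\xi|,|\zeta|\le\sqrt\ell$. The function $\lambda\mapsto M(z,\lambda\xi+\lambda^{-1}\zeta v)$ is subharmonic on the annulus $\ell^{-1/2}\le|\lambda|\le\ell^{1/2}$. On each boundary circle, one of the two summands has norm at most $1$ and the other at most $\ell$, so that $m\le a+C$. The maximum principle gives the same bound at $\lambda=1$.
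\end{proof}

Let $x\in\R^n$, let $v\in\R^n$ be a unit vector and let $\ell\ge2$. Completing $v$ to a real orthonormal basis gives coordinates $(\zeta,w)\in\C\times\C^{n-1}$ centered at $x$. The polydisc $\Theta=\{|\zeta|<\ell,\ |w_j|<1\}$ is a \emph{tube} of center $x$, direction $v$ and length $\ell$. We denote by $2\Theta$ and $4\Theta$ its dilates about $x$. For $T\ge1$, the tube is \emph{$T$-flat} if $M(x,8\ell v)\le T$.

\begin{lemma}\label{tube}
If $J\in\PP$ is real and $\Theta$ is $T$-flat, there is a holomorphic function $G$ on $4\Theta$, real at real points, such that $|J-2\re G|\le CT\log\ell$ on $4\Theta$.
\end{lemma}

\begin{proof}
After a convolution which changes $J$ by at most one, we may assume that $J$ is smooth. On the disc $D=\{|\zeta|<4\ell,\ w=0\}$, Jensen's formula gives $\int_DJ_{\zeta\bar\zeta}\le CT$. As $0\le J_{\zeta\bar\zeta}\le C$, the logarithmic potential of $1_DJ_{\zeta\bar\zeta}$ is $O(T\log\ell)$ on $D$. Thus $J(\zeta,0)=2\re g(\zeta)+O(T\log\ell)$ with $g$ holomorphic.

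The positivity of the Levi form gives $|J_{w_j\bar\zeta}|^2\le CJ_{\zeta\bar\zeta}$. The Cauchy transform of $1_DJ_{w_j\bar\zeta}$ is then $O(\sqrt{T\log\ell})$ on $D$: use the uniform bound within distance one of the pole, and the Cauchy--Schwarz inequality elsewhere. Thus $J_{w_j}(\zeta,0)=g_j(\zeta)+O(T\log\ell)$ with $g_j$ holomorphic. By Taylor's formula in $w$, the function $G=g+\sum g_jw_j$ satisfies the estimate. So does $\frac12(G(z)+\overline{G(\bar z)})$.
\end{proof}

\begin{proposition}\label{cover}
Let $J\in\PP$ be real, let $\rho$ be large enough and let $R\ge\rho^{1/5}$. The set
$$A=\{x\in\R^n:\ |x|\le R,\ \rho<\rho_J(x)\le2\rho\}$$
is covered by finitely many tubes $\Theta_j$, centered on $A$ and of length at most $\rho^{1/5}$, such that $\Theta_j$ is $T_j$-flat and
$$\sum_j(T_j\log\rho)^n\le CR^n\rho^{-\epsilon}.$$
\end{proposition}

\begin{proof}
Set $\ell_k=\rho^{5^{1-k}}$ and $a_k=\rho^{\epsilon(4n)^k}$, so that $a_{n+1}\le\ell_n^{1/4}$. If $x\in A$, there is $\xi$ with $\rho\le|\xi|\le2\rho$ and $M(x,\xi)\le\Gamma\log(2\rho)$. The line $\C\xi$ is then $(\ell_1,a_1)$-flat at $x$. We may thus split $A$ into sets $A_1,\dots,A_n$, according to the largest $k$ for which some $k$-dimensional subspace $V(x)$ is $(\ell_k,a_k)$-flat at $x$.

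Fix $k$ and set $s=a_k^{3n}=a_{k+1}^{3/4}$. Let $x\in A_k$, let $u\in V(x)$ be a unit vector, and let $x'\in A_k\cap B(x,s)$. Since $J$ is real, both $\C u$ and $\C\bar u$ are $(\ell_k,a_k)$-flat at $x$, hence $(\ell_k,a_k+Cs)$-flat at $x'$. For large $\rho$ we have $a_k+Cs+C\le a_{k+1}$ and $\ell_{k+1}\le\frac12\ell_k^{1/4}$. By Lemma \ref{span} and the maximality of $k$ at $x'$, both $u$ and $\bar u$ lie within $\ell_k^{-1/4}$ of $V(x')$.

Normalizing the longer of $\re u$ and $\im u$, we get a real unit vector $v$, independent of $x'$, which lies within $2\ell_k^{-1/4}$ of $V(x')$. As $48s\le\ell_k^{1/4}$, it follows that $m(x',24sv)\le a_k+C$. The tube of center $x'$, direction $v$ and length $3s$ is therefore $2a_k^2$-flat.

These tubes are parallel. Choosing centers whose projections on $v^\perp$ form a maximal $\frac12$-separated set, we cover $A_k\cap B(x,s)$ by at most $Cs^{n-1}$ of them. Since $A_k$ is covered by at most $C(R/s)^n$ such balls, its contribution to the sum is at most
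$$CR^ns^{-1}(a_k^2\log\rho)^n=CR^na_k^{-n}(\log\rho)^n\le CR^n\rho^{-\epsilon}.\qedhere$$
\end{proof}

\subsection{Compactly supported perturbations}

We now show that at a point of finite flatness radius, $J$ can be raised by a large amount without being changed far away. We use Berndtsson's theorem \cite[Theorem 1.1]{Bo}: for a psh weight on a pseudoconvex domain in $\C^n_z\times\C^n_\xi$, the logarithm of the weighted Bergman kernel of the slices $\{z=\mathrm{const}\}$, taken on the diagonal, is psh. If $B$ is a ball centered at $0$ and $W$ is continuous and psh on $\C^n\times\overline B$, with $W(z,e^{i\theta}\xi)=W(z,\xi)$, then evaluating this kernel at $\xi=0$ shows that
\begin{equation}\label{prekopa}
z\mapsto-\log\int_Be^{-W(z,\xi)}d\xi\quad\text{is psh.}
\end{equation}

\begin{proposition}\label{bump}
Let $J\in\PP$ with $\rho=\rho_J(0)<\infty$. For every $r\ge r_0(n,\kappa)$ there is a continuous function $\beta$ on $\C^n$ such that $J+\beta$ is psh and
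\begin{enumerate}
\item $-t\log r\le\beta\le0$, with $\beta(z)=-t\log r$ for $|z|\ge r^{n+3}$;
\item $\beta(z)\ge-nt\log\rho-C(1+|z|^2)$ for all $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widetilde J(z)$ be the mean of $J$ over $B(z,2r)$, and set
$$\mathcal V(z)=\int_{|\xi|<r}e^{-M(z,\xi)/t}d\xi,\qquad u_1=J-t\log\mathcal V,\qquad u_2=(1-r^{-2})J+r^{-2}\widetilde J.$$
The function $u_1$ is psh by (\ref{prekopa}), applied to $W=(J+M)/t$, and $u_1\le J+C$ since $\mathcal V\ge c$. The function $u_2$ is psh, and $|u_2-J|\le C$ since $|\widetilde J-J|\le Cr^2$.

Suppose that $\widetilde J_{v\bar v}(z)\le r^{-2n-2}$ for some unit vector $v$. By Jensen's formula,
$$\int_{|w|<1}M(z+w,rv)\,dw\le r^2\int_{B(z,2r)}J_{v\bar v}\le C.$$
As $m$ is Lipschitz, $m(z,\xi)\le C$ for all $\xi$ within distance one of the disc $\{\zeta v:|\zeta|\le r\}$. Hence $\mathcal V(z)\ge c_0r^2$ for some constant $c_0>0$. It follows that on the open set $\Omega=\{\mathcal V<c_0r^2\}$, the Levi form of $u_2$ is at least $r^{-2n-4}$. Thus
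$$u=\tfrac12\big(u_1+u_2-r^{-2n-4}|z|^2\big)-C_1$$
is psh on $\Omega$. We choose the constant $C_1$ so that $u-J\le-\frac12r^{-2n-4}|z|^2$ everywhere and $u-J<-t\log r$ outside $\Omega$.

Set $\beta=\max(u-J,-t\log r)$. It is constant near every point outside $\Omega$, so that $J+\beta$ is psh on $\C^n$, and it satisfies the first property. Finally, $M(z,\xi)\ge\frac12M(0,\xi)-C|z|^2$ and $\Gamma/2t=2n+1$. Therefore $\mathcal V(z)\le Ce^{C|z|^2}\rho^{2n}$, which gives the second property.
\end{proof}

\section{The equilibrium weight and jets of random sections}

In this section $L$ is ample and $h$ is at least $C^1$. Constants never depend on $d$, which is assumed to be large.

\subsection{Notations and regularity}\label{notations}

We write $\sigma=\sum\xi_j\sigma_j$, with independent standard Gaussian variables $\xi_j$ and a real orthonormal basis $(\sigma_j)$. This is also a Hermitian orthonormal basis of $H^0(X;L^d)$. Hence, for every complex linear form $l$ on this space,
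\begin{equation}\label{extremal}
E|l(\sigma)|^2=\sup\{|l(s)|^2:\ s\in H^0(X;L^d),\ \|s\|=1\}.
\end{equation}
Fix a smooth real weight $\phi_+\le\phi-1$ of positive curvature $\omega_+$. Then $\phi_++1\le\phi_e\le\phi$, and $\phi_e$ is $c_X$-invariant. Fix also a smooth radial function $\chi:\C^n\to[0,1]$, equal to $1$ for $|z|\le\frac12$ and to $0$ for $|z|\ge\frac34$.

Let $\varpi$ be a concave modulus of continuity on $[0,1]$, with $\varpi(\delta)\ge\delta$, such that $\nabla\phi$ has modulus $C\varpi$. We define the scale $\Lambda=\Lambda_d$ by
$$\Lambda=d\,\varpi(1/\Lambda),$$
so that $\sqrt d\le\Lambda=o(d)$. If $h$ is $C^{1,\alpha}$, we take $\varpi(\delta)=\delta^\alpha$, and $\Lambda=d^{1/(1+\alpha)}$. If $h$ is $C^2$, we take $\alpha=1$.

For $C^2$ metrics, the next lemma amounts to Berman's $C^{1,1}$-regularity theorem \cite[Theorem 3.4]{Be}. We adapt his argument, which goes back to Bedford and Taylor \cite{BT}.

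\begin{lemma}\label{regular}
Let $z$ range over a compact subset of a chart and let $\delta$ be small. For every probability measure $\nu$ on $B(0,\delta)$ with barycenter $\xi_\nu$,
$$\int\phi_e(z+\xi)\,d\nu(\xi)\le\phi_e(z)+C|\xi_\nu|+C\delta\varpi(\delta).$$
In particular, $\phi_e$ is Lipschitz.
\end{lemma}

\begin{proof}
A weight $\psi$ defines a function $\hat\psi(z,w)=\psi(z)+\log|w|^2$ on the total space of $L^{-1}$. Let $N=\{\hat\phi_+<0\}$. For large $k$, the Atiyah bundle of $L$ twisted by $L^k$ is globally generated. Its sections are holomorphic vector fields on $L^{-1}$ which span the tangent space off the zero section.

Let $y=(z,w)$ satisfy $-1\le\hat\phi_e(y)<0$. The flows of these fields and the inverse function theorem provide holomorphic maps $\Psi_\xi:N\to L^{-1}$, depending holomorphically on a small $\xi\in\C^n$, with $\Psi_0=\mathrm{id}$ and $\Psi_\xi(y)=(z+\xi,w)$. Their derivatives are bounded uniformly in $y$. The function $u=\int\hat\phi_e\circ\Psi_\xi\,d\nu$ is psh on $N$. On the compact set $\{\hat\phi=0\}$, Taylor's formula gives
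$$u\le\int\hat\phi\circ\Psi_\xi\,d\nu<\eta:=C|\xi_\nu|+C\delta\varpi(\delta).$$
The function $u^*(z,w)=\max_\theta u(z,e^{i\theta}w)$ is psh and non-decreasing in $|w|$. So $\{u^*<\eta\}$ is a locally pseudoconvex complete Hartogs domain containing $\{\hat\phi\le0\}$. It is therefore of the form $\{\hat\psi<0\}$ for a psh weight $\psi\le\phi$. Since $\psi\le\phi_e$, it contains $y$. Thus
$$\int\phi_e(z+\xi)\,d\nu-\phi_e(z)+\hat\phi_e(y)=u(y)<\eta,$$
and we let $\hat\phi_e(y)$ tend to $0$. Dirac masses give the last assertion.
\end{proof}

Fix a real analytic Morse function $p$ on $\R X$. Choose finitely many real charts $B(0,4)\subset\C^n$, with real frames $e$ of $L$, on which $p$ extends holomorphically and whose real balls $\{|x|\le\frac12\}$ cover $\R X$. In such a chart, set
$$U=\chi(z/4)\,\phi_e+C_0\max(|z|-1,0)^2.$$
As $\phi_e$ is Lipschitz, $U$ is psh on $\C^n$ for large $C_0$. For the same reason, it satisfies the inequality of Lemma \ref{regular} on all of $\C^n$ when $\xi_\nu=0$.

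We now dilate the coordinates by $\Lambda$. The function $U_d(z)=d\,U(z/\Lambda)$ equals $d\phi_e$ for $|z|\le\Lambda$, and $\int U_d(z+\xi)d\nu\le U_d(z)+C$ for every centered probability measure $\nu$ on the unit ball $B$. Let $J_d=U_d*\theta$, where $\theta$ is a radial mollifier supported in $B$. We apply the last inequality to the density $\theta$ and to the densities $|B|^{-1}1_B\pm c\,\partial^2\theta$, where $\partial^2$ is any real second derivative. With the submean inequality, this gives
$$0\le J_d-U_d\le C\qquad\text{and}\qquad|\partial^2J_d|\le C.$$
So $J_d$ is a real element of $\PP$, with $\kappa$ independent of $d$. When $\varpi(\delta)=\delta$, this shows that the regularizations of $U$ have uniformly bounded Hessians. Then $U_d\in\PP$, and in that case \emph{we take $J_d=U_d$ instead}.

We write $\rho_d=\rho_{J_d}$, and $f=\Lambda^{-n}\sigma/e^d$ for the random section in the dilated chart. If $|x|\le\Lambda/2$ and $|\xi|\ge C\Lambda$, then $M(x,\xi)\ge c\,d|\xi|^2/\Lambda^2$. Hence
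\begin{equation}\label{rhomax}
\rho_d(x)\le C\Lambda\qquad\text{for }|x|\le\Lambda/2.
\end{equation}

\subsection{H\"ormander's estimates and evaluation of one-jets}

We use H\"ormander's estimates in Demailly's form \cite[Th\'eor\`eme 5.1]{De}. If $\psi$ is a singular weight on a line bundle over $X$ with $dd^c\psi+\mathrm{Ric}(\omega_+)\ge\lambda\omega_+$, where $\lambda>0$ is continuous, then every $\bar\partial$-closed $(0,1)$-form $g$ is of the form $\bar\partial u$ with $\int|u|^2e^{-\psi}\le C\int\lambda^{-1}|g|^2e^{-\psi}$, provided the right hand side is finite.

Let $\gamma$ be a quasi-psh function on $X$ and $\lambda\ge0$ a continuous function such that
\begin{equation}\label{curv}
dd^c(d\phi_e+\gamma)\ge(\lambda-C)\omega_+.
\end{equation}
Take $\psi=(1-\frac{d_0}d)(d\phi_e+\gamma)+d_0\phi_+$ with a large fixed $d_0$, and set $\gamma'=(1-\frac{d_0}d)\gamma$. For every smooth section $s$ of $L^d$, we obtain $u$ such that $s-u$ is holomorphic and
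\begin{equation}\label{horm}
\int_X|u|^2e^{-d\phi_e-\gamma'}dx\le C\int_X\frac{|\bar\partial s|^2}{1+\lambda}\,e^{-d\phi_e-\gamma'}dx.
\end{equation}

\begin{proposition}\label{jets}
We have $E|f(z)|^2\le Ce^{J_d(z)}$ for $|z|\le\Lambda$. For real $x$ with $|x|\le\Lambda/2$,
$$\det\Cov(f,\partial_1f,\dots,\partial_nf)(x)\ge\rho_d(x)^{-C}e^{(n+1)J_d(x)}.$$
\end{proposition}

Both inequalities are unchanged when $(f,J_d)$ is replaced by $(e^{-G}f,J_d-2\re G)$, where $G$ is holomorphic and real at real points.

\begin{proof}
On balls of $X$ of radius $1/\Lambda$, the weight $d\phi$ is affine up to a bounded error. The mean value inequality gives $|s|^2e^{-d\phi}\le C\Lambda^{2n}$ on $X$ for every holomorphic section $s$ of norm one. The psh weight $\frac1d\log(|s|^2/C\Lambda^{2n})$ is thus below $\phi$, hence below $\phi_e$. By (\ref{extremal}), this proves the first inequality.

For the second one, center the dilated coordinates at $x$ and let $\rho=\rho_d(x)$. Change the frame by the exponential of a real affine function, so that $|J_d|\le C$ on the unit ball. We claim that there are $\gamma$ and $\lambda$ satisfying (\ref{curv}), and $Q\in[1,\rho^C]$, such that
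\begin{itemize}
\item $\gamma\le\log Q$ on $X$, and $\gamma\ge-\log Q$ on the shell $\frac12\le|z|\le1$;
\item $\gamma=(n+2)\log|z|^2+O(1)$ near $0$;
\item $1+\lambda\ge\Lambda^2/Q$ for $|z|\le\frac34$.
\end{itemize}
Let $r=r_1\rho^{2n}$, where $r_1$ is a large constant, and let $R=r^{n+3}$. If $R>\Lambda/4$, then $\Lambda\le\rho^C$, and we take $\lambda=0$ and $\gamma=(n+2)\chi(z/\Lambda)\log|z/\Lambda|^2$. Otherwise, let $\beta$ be given by Proposition \ref{bump} and consider the psh function
$$v=J_d+\beta+t\log r+(n+2)\log|z/R|^2+|z/R|^2-C_1.$$
We choose the constant $C_1$ so that $v<d\phi_e$ for $|z|=R$. On the shell, our choices of $t$ and $r$ give
$$v-d\phi_e\ge t\log r-nt\log\rho-2(n+2)(n+3)\log r-C\ge\log r-C>0.$$
Define $d\phi_e+\gamma$ to be $v$ on the unit ball, $\max(v,d\phi_e)$ for $1\le|z|\le R$, and $d\phi_e$ on the rest of $X$. This weight is psh, and its Levi form on the unit ball is at least $R^{-2}$ in the dilated coordinates. As $\gamma\le t\log r+C$, the claim follows.

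Let $P$ be an affine function whose coefficient vector has norm one, and apply (\ref{horm}) to $s=\Lambda^n\chi Pe^d$. Since $\phi_e\le\phi$, we get $\|s-u\|^2\le CQ^3$. Near $0$, the section $u$ is holomorphic and $|u|^2|z|^{-2n-2}$ is integrable, so that its one-jet vanishes. The function $f$ associated with $s-u$ therefore has one-jet $P$. By (\ref{extremal}), the covariance of the one-jet of the random function $f$ is at least $cQ^{-3}\,\mathrm{Id}$.
\end{proof}

\subsection{Flatness outside the bulk}

The proof of the next proposition is modelled on Caffarelli's study of the obstacle problem \cite{Ca}. Proposition \ref{bump} compensates for the lack of uniform ellipticity.

\begin{proposition}\label{outside}
Assume that $h$ is $C^2$. For almost every real point $x$ of a chart with $|x|\le\frac12$ and $x\notin B_h$, the radius $\rho_d(\sqrt d\,x)$ tends to infinity with $d$.
\end{proposition}

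\begin{proof}
We use the following maximum principle.
\begin{quote}
(MP) If $u$ is continuous and psh near a closed ball $\overline B\subset\{|z|<\Lambda\}$, then $u-J_d$ attains its maximum over $\overline B$ at a point of $\partial B$ or of $D_h$.
\end{quote}
Indeed, if not, let $\mu$ be this maximum. For small $\eta>0$, replacing $J_d=d\phi_e$ by $\max(J_d,u-\mu+\eta)$ on $B$ would give a larger psh weight which is still below $d\phi$.

Center the dilated coordinates at $x$, and apply Proposition \ref{bump} with $r=r_1\rho_d(0)^{2n}$, so that $\beta(0)>-t\log r$. By (MP), the ball of radius $r^{n+3}$ meets $D_h$ or has radius at least $\Lambda/2$. Hence $\rho_d(0)\ge d^c$ for large $d$ if $x\notin D_h$.

It remains to consider a density point $x$ of $D_h\cap\R^n$ in $\R^n$. We assume that $\rho_d(0)\le\rho$ along a subsequence, and prove that $x\in B_h$. Subtract from $d\phi$ and $J_d$ their common affine part at $x$. Along a further subsequence, they converge locally uniformly to a quadratic form $q$ and to a real $J\in\PP$ with $\rho_J(0)\le\rho$. The function $w=q-J$ is non-negative, and it vanishes on $\R^n$ because $x$ is a density point. Property (MP) passes to the limit, with $J$ and $S=\{w=0\}$ in place of $J_d$ and $D_h$. The Levi form of $q$ at $\xi$ is at least $M(0,\xi)$, which is positive for $|\xi|\ge\rho$. Thus $\omega$ is positive at $x$.

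\emph{The function $w$ is convex.} Fix $\xi$ and set $g(z)=w(z)-\frac12(w(z+\xi)+w(z-\xi))$. This function is bounded, it is non-positive on $S$, and $J+g=\frac12(J(z+\xi)+J(z-\xi))-q(\xi)$ is psh. Let $0<\eta<1$, and let $\beta$ be given by Proposition \ref{bump} for $J$. When $r$ is large, $(1-\eta)g+\eta\beta$ is non-positive for $|z|\ge r^{n+3}$ and on $S$. By (MP), it is non-positive everywhere, so that
$$(1-\eta)g(z)\le\eta\big(nt\log\rho+C(1+|z|^2)\big).$$
Letting $\eta$ tend to $0$ gives $g\le0$.

\emph{The set $S$ is a neighborhood of $0$.} It is closed, convex, invariant under conjugation, and it contains $\R^n$. Hence $S=\R^n+iS'$ with $S'$ convex and symmetric. If $S'$ is not a neighborhood of $0$, it lies in the kernel of a non-zero real linear form $l$. Take $r$ large, so that $\beta(0)>-t\log r$, and then $\eta>0$ small. By (MP), the maximum of $\beta+\eta|l(\im z)|$ over $\{|z|\le r^{n+3}\}$ is attained at an interior point where $l(\im z)=0$. But the Laplacian of $\beta$ is at least $-C$. The mean of our function over a sphere of small radius $s$ about this point thus exceeds the maximum by at least $c\eta s-Cs^2>0$, a contradiction.

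\emph{Conclusion.} Choose $s>0$ with $\overline B(0,2s)\subset S$, and let $|z_0|<s$. There is $c>0$ such that, for large $d$ in the subsequence and all such $z_0$, the function $u=d\phi-c|z-z_0|^2$ is psh near $\overline B(z_0,s)$ and $u-J_d<0$ on $\partial B(z_0,s)$. As $u-J_d\le0$ on $D_h$, (MP) gives $d\phi(z_0)\le J_d(z_0)$. So $D_h$ contains a neighborhood of $x$.
\end{proof}

\subsection{Scaling limits}

The following lemma is a version of the usual asymptotics of the Bergman kernel in the bulk, compare \cite{Be}.

\begin{lemma}\label{limit}
Let $x_d\in\R X$ converge to an interior point of $D_h$. Take coordinates centered at $x_d$ which differ from the dilated ones by real linear maps, bounded with bounded inverses. Assume that in suitable real frames the weights $\Phi_d$ of $h^d$ converge locally uniformly to $\Phi$. Assume also that for some $c>0$ and every $R\ge1$, the Levi form of $\Phi_d$ is at least $c/R$ on $B(0,R)$ for large $d$. Then, after multiplication by constants, $\sigma$ converges in law, locally uniformly, to the real Gaussian entire function whose covariance is the Bergman kernel $\mathcal K$ of the space $\mathcal F$ of entire functions in $L^2(e^{-\Phi})$.
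\end{lemma}

\begin{proof}
Normalize the function $f$ which represents a section so that the measure $|\sigma|_{h^d}^2dx$ is $(1+o(1))|f|^2e^{-\Phi}$ times Lebesgue measure on compact sets. Let $\mathcal K_d(z,z')=E\big(f(z)\overline{f(z')}\big)$. Sections of norm one subconverge to elements of the unit ball of $\mathcal F$. By (\ref{extremal}), the kernels $\mathcal K_d$ are locally bounded and $\limsup\mathcal K_d(z,z)\le\mathcal K(z,z)$.

Conversely, let $F\in\mathcal F$ have norm one, and apply (\ref{horm}) with $\gamma=0$ to $\chi(z/R)F$. Since $\phi_e=\phi$ near the limit of $x_d$, the correction has squared norm at most $C/R$ for large $d$. It is holomorphic on $B(0,R/2)$, so that its value at a fixed point is $O(R^{-1/2})$. Letting $R$ grow, we get $\liminf\mathcal K_d(z,z)\ge\mathcal K(z,z)$.

A function holomorphic in $(z,\bar z')$ is determined by its values on the diagonal. By Montel's theorem, $\mathcal K_d$ converges to $\mathcal K$ locally uniformly. Tightness follows from the mean value inequality.
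\end{proof}

\section{Betti numbers of random real hypersurfaces}

\subsection{Two consequences of the Kac--Rice formula}

Let $F$ be a smooth centered Gaussian map from an open subset of $\R^k$ to $\R^k$, such that $F(x)$ is non-degenerate for each $x$. Its zeros are almost surely non-degenerate, and their expected number in a Borel set is the integral over this set of
\begin{equation}\label{rice}
(2\pi)^{-k/2}\det\Cov(F(x))^{-1/2}\,E\big(|\det dF(x)|\ \big|\ F(x)=0\big),
\end{equation}
see \cite[Theorem 6.2 and Proposition 6.5]{AW}.

Let $f$ be a Gaussian function with non-degenerate one-jets on a Riemannian $k$-manifold, and let $p$ be a Morse function. Apply the above to $F=(f,v_2f,\dots,v_kf)$, where $(v_j)$ is a local orthonormal frame of $\ker dp$. We find that almost surely $\{f=0\}$ is smooth and $p$ restricts to a Morse function on it. If at some point the covariance of the one-jet is at least $\eta^2$ and that of the two-jet at most $1$, then the density of critical points there is at most
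\begin{equation}\label{density}
C\eta^{-k}\big(1+|\nabla^2p|/|\nabla p|\big)^{k-1}.
\end{equation}

For holomorphic maps, the power of $\eta$ becomes a logarithm after integration. The use of Taylor polynomials together with B\'ezout's theorem is in the spirit of Yomdin \cite{Yo}.

\begin{lemma}\label{count}
Let $F$ be a centered Gaussian holomorphic map from $\{|z_j|<2\}$ to $\C^n$, real at real points, with $E|F|^2\le1$. For $0<\eta\le\frac12$, its expected number of zeros in
$$\Omega=\{x\in(-1,1)^n:\ \Cov F(x)>\eta^2\,\mathrm{Id}\}$$
is at most $C|\log\eta|^n$, where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Write $F(z)=a(z)\xi$, where $\xi$ is a standard Gaussian vector and $a$ is holomorphic, of Hilbert--Schmidt norm at most one. By Cauchy's estimates, the Taylor polynomial $a_N$ of degree $N$ is $C(3/4)^N$-close to $a$ in $C^1([-1,1]^n)$. The density (\ref{rice}) equals
$$(2\pi)^{-n/2}\det(aa^*)^{-1/2}\,E\big|\det\big(da\,(1-a^*(aa^*)^{-1}a)\xi\big)\big|.$$
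This expression is locally $C\eta^{-C}$-Lipschitz in $(a,da)$, as long as these are bounded and $aa^*\ge\eta^2/4$. For some $N\le C|\log\eta|$, the densities of $F$ and of $a_N\xi$ thus differ by at most one on $\Omega$. The second one has integral at most $N^n$, by B\'ezout's theorem.
\end{proof}

\subsection{Distribution of critical points}

For a Borel set $A\subset\R X$, let $|A|$ be its measure for a fixed smooth volume on $\R X$, and set
$$\mu_d(A)=\Lambda^{-n}E\,\#\big(A\cap\Crit(p_{|\R C_\sigma})\big).$$

\begin{proposition}\label{crit}
Let $h$ be $C^1$. There is $\rho_0$ such that for every $\rho\ge\rho_0$ and every Borel subset $A$ of the real ball $\{|x|\le\frac12\}$ of a chart,
$$\mu_d(A)\le C\rho^{-\epsilon}+\rho^C\Big(\big|\{x\in A:\rho_d(\Lambda x)\le\rho\}\big|+\Lambda^{-n}\Big).$$
\end{proposition}

\begin{proof}
We work in the dilated coordinates. Let $\Delta(z)=\Lambda|(\nabla p)(z/\Lambda)|$. This function is $C$-Lipschitz. As $p$ is Morse, the integral of $\Delta^{1-n}$ over the real points where $\Delta\le\eta$ is at most $C\eta$, for $\eta\le1$. Proposition \ref{jets}, Cauchy's estimates and (\ref{density}) bound the density of critical points by
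\begin{equation}\label{crude}
\rho_d(x)^{C_2}\big(1+1/\Delta(x)\big)^{n-1}
\end{equation}
for some constant $C_2$. Integrating over the points where $\rho_d\le\rho$ gives the second term.

By dyadic summation and (\ref{rhomax}), it now suffices to show that for $\rho_0\le\rho\le C\Lambda$, the set
$$A_\rho=\{x\in\R^n:\ |x|\le\Lambda/2,\ \rho<\rho_d(x)\le2\rho\}$$
contains on average at most $C\Lambda^n\rho^{-\epsilon}$ critical points. By (\ref{crude}), its part where $\Delta\le\rho^{-C_2}$ contributes $O(1)$, which is acceptable. Let $A'_\rho$ be the remaining part.

Cover $A_\rho$ by the tubes of Proposition \ref{cover}. Let $\Theta$ be one of them, which is $T$-flat, and note that $4\Theta\subset\{|z|<\Lambda\}$. Let $\tilde f=e^{-G}f$, with $G$ given by Lemma \ref{tube}. By Proposition \ref{jets} and Cauchy's estimates, the one-jet of $\tilde f$ has variance at most $\rho^{CT}$ on $2\Theta$. At points of $A_\rho\cap\Theta$, the determinant of its covariance is at least $\rho^{-CT}$. The least eigenvalue is then also at least $\rho^{-CT}$, with a larger $C$.

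Let $q=\nabla p/\sup_{2\Theta}|\nabla p|$. At a point $x\in A'_\rho\cap\Theta$, we have $\sup_{2\Theta}\Delta\le\Delta(x)+C\rho\le\rho^C\Delta(x)$, so that $|q_j(x)|\ge\rho^{-C}$ for some $j$. For this $j$, the holomorphic map
$$F^{(j)}=\big(\tilde f,\ (q_j\partial_k\tilde f-q_k\partial_j\tilde f)_{k\ne j}\big)$$
has covariance at least $\rho^{-CT}$ at $x$, and it vanishes at $x$ if $x$ is a critical point. We rescale $\Theta$ to the unit polydisc and apply Lemma \ref{count} to the $n$ maps $\rho^{-CT}F^{(j)}$. The expected number of critical points in $A'_\rho\cap\Theta$ is thus at most $C(T\log\rho)^n$. Proposition \ref{cover} bounds the sum over all tubes by $C\Lambda^n\rho^{-\epsilon}$.
\end{proof}

\subsection{Proof of the main results}

\subsubsection{Proof of Theorem \ref{main}}

Here $\Lambda=\sqrt d$. We use the approximate additivity of Betti numbers given by the Mayer--Vietoris sequence, as is done for random complexes in \cite{YSA}. Let $\eta>0$ be small and $R\ge1$. Let $K\subset(-\frac12,\frac12)^n$ be a convex body of volume at least $1-\eta$, with smooth positively curved boundary. Constants denoted by $C_K\ge1$ depend only on $K$. The other ones do not depend on $\eta$, $K$ or $R$.

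\emph{Packing of the bulk.} Choose finitely many disjoint closed coordinate balls in $(\R X\cap B_h)\setminus\Crit(p)$ which fill this set up to measure $\eta$. We take them so small that on each of them, after a linear change of coordinates, the matrix $g$ of the metric satisfies $g^{-1/2}K\subset(-\frac12,\frac12)^n$ and $|\sqrt{\det g}-1|\le\eta$. Consider the bodies
$$x+\tfrac R{\sqrt d}\,g(x)^{-1/2}K,\qquad x\in\tfrac R{\sqrt d}\Z^n,$$
which are contained in these balls, and call them $K_1,\dots,K_N$. They are disjoint. For large $d$,
$$NR^nd^{-n/2}=\Vol_h(\R X\cap B_h)+O(\eta),$$
and the complement $A_d\subset\R X$ of their union satisfies $|A_d\cap B_h|\le C\eta$. Propositions \ref{outside} and \ref{crit} give
\begin{equation}\label{gaps}
\limsup_{d\to\infty}\mu_d(A_d)\le C\inf_{\rho\ge\rho_0}(\rho^{-\epsilon}+\rho^C\eta)\le C\eta^c.
\end{equation}

\emph{Contribution of one body.} In the affine coordinates in which $K_j$ becomes $RK$, and in a suitable real frame, the weight of $h^d$ converges to $2\pi|\im z|^2$ in $C^2_{\rm loc}$. Lemma \ref{limit} applies along any convergent sequence of centers. So, uniformly in $j$, the section converges in law to the Bargmann--Fock field $f_\infty$, whose covariance on $\R^n$ is $e^{-\frac\pi2|x-x'|^2}$. This field is stationary, with non-degenerate one-jets.

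The restriction of a non-zero linear form to $\partial(RK)$ is Morse with two critical points, and its ratio $|\nabla^2|/|\nabla|$ is at most $C_K$ divided by the distance to them. For large $d$ the same holds for $p$, which after normalization is close to a linear form. By (\ref{density}),
\begin{equation}\label{boundary}
E\,\#\Crit(p_{|\R C_\sigma\cap\partial K_j})\le C_KR^{n-1}.
\end{equation}
When $n=1$, this intersection is almost surely empty.

We claim that, uniformly in $j$,
\begin{equation}\label{local}
E\,b_i(\R C_\sigma\cap K_j)\longrightarrow E\,b_i(\{f_\infty=0\}\cap RK)=:R^na_i(K,R).
\end{equation}
Take any sequence of bodies. By Skorokhod's theorem, we may assume that the convergence of the fields is almost sure. Almost surely, $f_\infty$ vanishes transversally on $RK$ and on its boundary. The Betti numbers $b^{(d)}$ on the left of (\ref{local}) are then eventually equal to the Betti number $b$ on the right.

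Let $Y_d$ be the total number of critical points of the coordinate $x_1$ on the zero set in $RK$ and on its boundary, and let $Y$ be the same number for $f_\infty$. Morse theory for manifolds with boundary gives $b^{(d)}\le Y_d$ and $b\le Y$. Non-degenerate critical points persist, so that $\liminf Y_d\ge Y$. By (\ref{rice}), (\ref{density}) and dominated convergence, $EY_d\to EY\le CR^n+C_KR^{n-1}$. Fatou's lemma, applied to $b^{(d)}$ and to $Y_d-b^{(d)}$, proves (\ref{local}). We also get $a_i(K,R)\le C+C_K/R$.

\emph{Gluing.} Let $Z'=\R C_\sigma\cap\bigcup K_j$, let $Z''$ be the closure of its complement in $\R C_\sigma$, and let $\Sigma$ be their common boundary. Almost surely, $\Sigma$ is smooth and contains no critical point of $p_{|\R C_\sigma}$. The Mayer--Vietoris sequence and Morse theory give
$$|b_i(\R C_\sigma)-b_i(Z')|\le b_*(Z'')+b_*(\Sigma)\le\#\Crit(p_{|Z''})+2\,\#\Crit(p_{|\Sigma}).$$
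Choose $R=C_K/\eta$, so that $a_i(K,R)\le C$. From (\ref{gaps}), (\ref{boundary}) and (\ref{local}),
$$\limsup_{d\to\infty}\big|d^{-n/2}E(b_i)-a_i(K,R)\Vol_h(\R X\cap B_h)\big|\le C\eta^c.$$
The choice of $(K,R)$ depends only on $n$ and $\eta$. Any limit point $a_{n,i}$ of $a_i(K,R)$, as $\eta$ tends to $0$, therefore satisfies the conclusion for all $(X,L,h)$.

Finally, for smooth metrics of positive curvature, $\liminf d^{-n/2}E(b_i)\ge\exp(-2e^{70n})\Vol_h(\R X)$ by \cite{GW3}. This is proved there for real coefficients, and so holds for $\Z/2\Z$ coefficients as well. Hence $a_{n,i}>0$. \qed

\subsubsection{Proof of Theorem \ref{holder}}

By Morse's inequalities and Proposition \ref{crit} with $\rho=\rho_0$,
$$E(b_*)\le\Lambda^n\mu_d(\R X)=O(\Lambda^n).$$
This gives both upper bounds. For the lower bounds we use the following form of the barrier method of \cite{NS1,GW3}.

\begin{lemma}\label{barrier}
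Let random functions $f_d$ converge in law, uniformly on a closed real ball $\overline B$, to a centered Gaussian function $f_\infty$. Assume that $\int f_\infty d\nu$ has positive variance for every non-zero signed measure $\nu$ on $\overline B$. Then, with probability bounded from below for large $d$, the zero set of $f_d$ has a connected component contained in $B$.
\end{lemma}

\begin{proof}
The support of the law of $f_\infty$ is a closed linear subspace of $C^0(\overline B)$. By the Hahn--Banach theorem, it is the whole space. So the open set of functions which are positive at the center and negative on $\partial B$ has positive measure.
\end{proof}

For $\alpha=1$, optimality follows from Theorem \ref{main}. For $\alpha<1$, take a real chart and set $\phi=\phi_++\eta\,\chi(z)|\im z|^{1+\alpha}$, which is $C^{1,\alpha}$. The Levi form of $|\im z|^{1+\alpha}$ is at least $c|\im z|^{\alpha-1}$, and the terms involving derivatives of $\chi$ are bounded. For small $\eta>0$, the weight $\phi$ is thus psh and $D_h=X$.

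Lemma \ref{limit} applies at the real points with $|x|\le\frac14$, with $\Phi=\eta|\im z|^{1+\alpha}$, because $d/\Lambda^2$ tends to $0$. For every polynomial $P$, the space $\mathcal F$ contains $P(z)\prod_j(\sin(\delta z_j)/\delta z_j)^k$ for large $k$ and all $\delta>0$. Letting $\delta$ tend to $0$, we see that no non-zero measure on the real unit ball annihilates $\mathcal F$. Lemma \ref{barrier} then applies, uniformly, to $c\Lambda^n$ disjoint balls of radius $1/\Lambda$. Hence $E(b_0)\ge c\,d^{n/(1+\alpha)}$. \qed

\subsubsection{Proof of Theorem \ref{big}}

We use a projective bundle over an abelian variety, in the manner of Cutkosky \cite{Cu}. The extra components will come from the curved boundary of the ample cone.

\emph{The manifold.} Let $k=16$ and $Y=\C^k/(\Z^k+i\Z^k)$. Fix $\vartheta\in\R^k$ such that $l\cdot\vartheta$ is irrational for every non-zero $l\in\Z^k$. For $I=(I_1,I')\in\mathbb N\times\mathbb N^{k-1}$ with $|I|\le d$, set
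$$A_I=\begin{pmatrix}I_1&{}^tI'\\ I'&d\,\mathrm{Id}\end{pmatrix}.$$
Let $N_{d,I}$ be the real line bundle over $Y$ whose sections are the functions satisfying
$$\theta(w+j+il)=\exp\big(\pi\,l\cdot A_Il-2\pi i\,l\cdot A_Iw+2\pi i\,d\,l\cdot\vartheta\big)\theta(w),\qquad j,l\in\Z^k.$$
We equip it with the metric $|\theta|^2e^{-2\pi y\cdot A_Iy}$, where $y=\im w$.

This bundle has no non-zero section unless $A_I$ is positive definite. This is classical if $A_I$ has a negative eigenvalue. If $A_Il=0$ for a non-zero integer vector $l$, then a section is bounded, hence constant, on each line $w+\C l$, and it vanishes by the choice of $\vartheta$.

If $A_I>0$, the space of sections has dimension $\det A_I$, and its Bergman kernel is the periodization of the Bargmann--Fock kernel. On the diagonal, it equals
$$\det A_I\,e^{2\pi y\cdot A_Iy}(1+\varepsilon_I(w)),\qquad|\varepsilon_I|\le\sum_{(j,l)\ne0}e^{-\frac\pi2(j\cdot A_Ij+l\cdot A_Il)}.$$
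The minimum of $A_I$ on $\Z^k\setminus\{0\}$ is at least one. By a packing argument, $\varepsilon_I$ is uniformly bounded, and it tends to $0$ when this minimum tends to infinity.

Let $X$ be the bundle of hyperplanes in $\bigoplus_{|I|\le1}N_{1,I}$, of dimension $2k=32$. Let $L=\mathcal O(1)$ with the induced smooth metric, and let $dx$ be the product of the Haar measure of $Y$ with the Fubini--Study volume of the fibers. Then $H^0(X;L^d)$ is the orthogonal sum of the spaces $H^0(Y;N_{d,I})$, whose squared norms are multiplied by $\binom dI^{-1}$, up to a common constant. Its dimension is at least $cd^{2k}$, so that $L$ is big. In logarithmic coordinates $\tau\in\C^k$ on the fibers, the variance of the random section is a constant times
\begin{equation}\label{variance}
\sum_{A_I>0}\binom dIe^{2I\cdot\re\tau}\det A_I\,e^{2\pi y\cdot A_Iy}(1+\varepsilon_I).
\end{equation}

\emph{Local coordinates.} Let $\lambda=d^{1/4}$, let $w^0\in\R^k$, and let $a\in[\frac1{64},\frac1{32}]^{k-1}$ have first coordinate $a_1=\sqrt2/64$. We will use that $\operatorname{dist}(ja_1,\Z)\ge c/|j|$ for non-zero integers $j$. Set $I^a=d(|a|^2,a)$ and
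$$s=\lambda\,(1,-2a)\cdot(I-I^a),\qquad v=\sqrt{\lambda/d}\,(I'-da).$$
Then $\det A_I=d^{k-1}(s-|v|^2)/\lambda$, and $A_I>0$ if and only if $s>|v|^2$.

As $I$ ranges over $\Z^k$, the point $(s,v)$ describes an affine lattice whose covering radius tends to $0$. Indeed, the first two coordinates of $I$ give the plane lattice generated by $(\lambda,0)$ and $(-2\lambda a_1,\sqrt{\lambda/d})$. Its covolume is $d^{-1/8}$ and, by the choice of $a_1$, its non-zero vectors have length at least $cd^{-1/16}$. Its covering radius is thus $O(d^{-1/16})$. The other coordinates of $v$ have mesh $\sqrt{\lambda/d}$.

The function $H(I)=\log\binom dI$, extended by the Gamma function, is concave, and its Hessian is $O(1/d)$ within distance $cd$ of the points $I^a$. Define coordinates $(\zeta,z)\in\C^k\times\C^k$ by
\begin{align*}
\tau&=-\tfrac12\nabla H(I^a)+\lambda(\zeta_1-\tfrac12)(1,-2a)+\sqrt{\lambda/d}\,(0,\zeta'),\\
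w&=w^0+\big(\sqrt\lambda\,z_1,\ z'/\sqrt d-\sqrt\lambda\,z_1a\big).
\end{align*}
In the coordinates $z$, the quadratic form $A_I$ becomes
$$Q_{s,v}(z)=(z'+z_1v)^2+(s-|v|^2)z_1^2.$$
A non-zero period $j\in\Z^k$ has squared length $j_1^2/\lambda+d|j'+j_1a|^2\ge c\sqrt{d/\lambda}$ in these coordinates. Hence $\varepsilon_I$ tends to $0$ when $(s,v)$ stays in a compact subset of $\{s>|v|^2\}$.

\emph{The scaling limit.} Divide the section by $e^{I^a\cdot\tau}$ and by a suitable constant. Then (\ref{variance}) becomes a Riemann sum for
$$\int_{s>|v|^2}(s-|v|^2)\exp\big(-s+2(s,v)\cdot\re\zeta+2\pi Q_{s,v}(\im z)\big)\,ds\,dv,$$
in which each term is multiplied by $(1+\varepsilon_I)\exp\big(H(I)-H(I^a)-\nabla H(I^a)\cdot(I-I^a)\big)$. These factors are bounded, by concavity. They tend to $1$ on compact subsets of $\{s>|v|^2\}$, where $|I-I^a|=O(\sqrt{d/\lambda})$. For $(\zeta,z)$ in a small fixed complex ball, the integrand is at most $Ce^{-s/2}$. So the variance converges to this integral, uniformly in $a$ and $w^0$.

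As in Lemma \ref{limit}, the section then converges in law. The covariance of the limit at real points $(\zeta,z)$ and $(\tilde\zeta,\tilde z)$ is
$$\int_{s>|v|^2}(s-|v|^2)\exp\big(-s+(s,v)\cdot(\zeta+\tilde\zeta)-\tfrac\pi2Q_{s,v}(z-\tilde z)\big)\,ds\,dv.$$
Let $\overline B$ be a smaller closed real ball centered at $0$. Gaussians have positive Fourier transforms. A measure $\nu$ on $\overline B$ with zero variance therefore satisfies $\int e^{(s,v)\cdot\zeta+i\xi\cdot z}d\nu=0$ for all $s>|v|^2$ and $\xi\in\R^k$. By analytic continuation, $\nu=0$. So Lemma \ref{barrier} applies to $B$, uniformly in $a$ and $w^0$.

\emph{Counting the balls.} For fixed $a$, the torus $\R^k/\Z^k$ has volume $(d^{k-1}/\lambda)^{1/2}$ and large injectivity radius in the coordinates $z$. Varying $w^0$ gives $c(d^{k-1}/\lambda)^{1/2}$ disjoint embedded copies of $B$ in $\R X$.

Suppose that copies associated with $a$ and $\tilde a$ meet. We have $\nabla H(I^a)-\nabla H(I^{\tilde a})=O(|a-\tilde a|)$, so the first coordinate of $\tau$ gives $\lambda|\zeta_1-\tilde\zeta_1|\le C|a-\tilde a|$. The other coordinates then give $\lambda|a-\tilde a|\le C|a-\tilde a|+C\sqrt{\lambda/d}$, whence $|a-\tilde a|\le C/\sqrt{d\lambda}$. There are thus $c(d\lambda)^{(k-2)/2}$ values of $a$ whose copies are disjoint. Altogether,
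$$E(b_0)\ge c\,(d^{15}/\lambda)^{1/2}(d\lambda)^7=c\,d^{16+\frac18}.\eqno\qed$$

\subsection{Final remarks}

1. The limit in Theorem \ref{main} is not determined by the germ of $h$ along $\R X$, and $B_h$ cannot be replaced by $D_h\cap\{\omega>0\}$. On $\C P^1$, take a real psh weight $\phi_0$ which is harmonic near $\R P^1$. Add to it a non-negative $c_X$-invariant function, supported in this neighborhood and vanishing exactly to second order along $\R P^1$. By the maximum principle, the equilibrium weight is $\phi_0$. The real locus lies in $D_h$ and the curvature is positive along it, yet the limit is zero.

2. If $h$ is $C^2$ and $D_h$ does not meet $\R X$, the proof of Proposition \ref{outside} gives $\rho_d\ge d^c$ uniformly. Proposition \ref{crit} then shows that $E(b_*)=O(d^{\frac n2-c'})$ for some $c'>0$.

3. The proofs work for any field of coefficients, on which the constants $a_{n,i}$ may depend. They give neither the values of these constants nor a rate of convergence in Theorem \ref{main}. We have not tried to optimize the dimension or the exponent in Theorem \ref{big}.

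\end{document}
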